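\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[left=1in,right=1in,top=1.1in,bottom=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\bX}{\mathbf X}
\newcommand{\1}{\mathbf 1}
\newcommand{\cb}{\mathcal B}
\newcommand{\cf}{\mathcal F}
\newcommand{\ch}{\mathcal H}
\newcommand{\ck}{\mathcal K}
\newcommand{\co}{\mathcal O}
\newcommand{\cu}{\mathcal U}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
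\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Kakutani's theorem for Gaussian RDEs]{Kakutani's theorem for differential equations driven by Gaussian rough paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the sets visited by the solution of a rough differential equation driven by a centered Gaussian process, under H\"ormander's bracket condition. We prove that the probability of hitting a Borel set is bounded above and below by constant multiples of one explicit capacity. In particular, a set is polar if and only if its capacity vanishes. No Markov property, self-similarity or stationarity is assumed. To our knowledge, the upper bound is new already for fractional Brownian motion itself, for which the known bound involves a Hausdorff measure.
\end{abstract}

\maketitle
\tableofcontents

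\section{Introduction}

Let $B$ be a Brownian motion in $\R^n$, $n\ge3$. By a theorem going back to Kakutani \cite{Ka}, $B$ hits a set with positive probability exactly when this set has positive Newtonian capacity. Quantitatively, for $0<a<b$ and for all Borel subsets $A$ of a fixed compact set,
\begin{equation}\label{eq:kakutani}
\PP\big(B([a,b])\cap A\neq\emptyset\big)\asymp \Capa_{n-2}(A),
\end{equation}
where $\Capa_\delta$ is the capacity associated with the kernel $|x-y|^{-\delta}$ (see \cite{BPP,MP}). The two halves of \eqref{eq:kakutani} have different origins. The lower bound is a second moment computation and only requires density estimates. The upper bound is obtained by restarting the process when it first hits $A$, and so rests on the strong Markov property.

This property is lost for equations of the form
\begin{equation}\label{eq:rde}
Z_t=z+\int_0^tV_0(Z_s)\,ds+\sum_{i=1}^d\int_0^tV_i(Z_s)\,dX^i_s ,
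\end{equation}
driven by a Gaussian rough path $X$. A great deal is nevertheless known about the density of $Z_t$. Existence and smoothness are proved in \cite{CF,CHLT}. Gess, Ouyang and Tindel \cite{GeOT} obtained upper bounds and Varadhan estimates for general Gaussian drivers. For fractional Brownian motion there are also sharp local lower bounds \cite{GOT} and optimal tail estimates \cite{BGW}.

One of the main purposes of such estimates is a potential theory for $Z$, and here the picture is incomplete even when $Z$ is a fractional Brownian motion $B^H$. For $n>1/H$, the results of Testard \cite{Te} and Xiao \cite{Xi99} (see also \cite{BLX,Xi09}) give
\begin{equation}\label{eq:gap}
c\,\Capa_{n-1/H}(A)\le\PP\big(B^H([a,b])\cap A\neq\emptyset\big)\le C\,\mathrm{Haus}_{n-1/H}(A),
\end{equation}
with a Hausdorff measure on the right. These bounds leave undecided every set of zero capacity and positive Hausdorff measure. The gap has been closed for the Brownian sheet \cite{KS}, which has a Markov structure. Without such a structure, even the polarity of a single point in the critical dimension required the delicate covering method of Talagrand \cite{Ta,DMX}. For elliptic equations driven by $B^H$, Baudoin, Nualart, Ouyang and Tindel \cite{BNOT} proved the lower bound in \eqref{eq:gap}, and an upper bound with an arbitrarily small loss in the index $n-1/H$. Geng and Wang \cite{GW} recently extended estimates of this type to hypoelliptic equations.

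In this article we prove the full analogue of \eqref{eq:kakutani} for equation \eqref{eq:rde}. Let $\si(u)$ be the typical size of an increment of $X$ over a time $u$. Let $\dd$ be the Carnot--Carath\'eodory distance of $V_1,\dots,V_d$, and let $v(x,r)$ be the volume of its balls. Theorem \ref{thm:main} below states that
\begin{equation}\label{eq:intro}
\PP\big(Z([a,b])\cap A\neq\emptyset\big)\asymp\Capa_K(A),
\qquad
K(x,y)=\int_0^T\frac{du}{v\big(x,\dd(x,y)+\si(u)\big)} .
\end{equation}
This identifies the polar sets of $Z$. For $Z=B^H$ with $H\in(1/4,1)$, it replaces the Hausdorff measure in \eqref{eq:gap} by the capacity. Our assumptions are of two kinds.

\noindent\emph{(i)} The noise satisfies a mixed variation condition and a non-determinism condition, as in \cite{GeOT}, both at the scale $\si$ (Hypothesis \ref{hyp:X}). No sign condition on the correlations of increments is needed.

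\noindent\emph{(ii)} The fields $V_1,\dots,V_d$ satisfy H\"ormander's condition, with no equiregularity assumption, and the drift does not dominate the noise at small scales (Hypothesis \ref{hyp:V}). In the elliptic case every smooth bounded drift is allowed.

Let us describe what replaces the Markov property. At the hitting time of $A$, the memory of the noise may carry the solution away from $A$ at some scales, and these might be precisely the scales which carry the equilibrium potential of $A$. We show that this is unlikely. We sort the scales by the size of their contribution to the potential. Within each group, a first moment bound shows that the noise has its typical size at more than half of the scales, simultaneously for all visits to $A$, outside an event whose probability is at most a multiple of the capacity. At the remaining scales, a conditional lower bound on the density does the work of the Markov property.

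Section \ref{sec:prelim} contains our hypotheses and the tools taken from rough paths and sub-Riemannian geometry. In Section \ref{sec:density} we prove conditional and weighted density bounds. Section \ref{sec:hitting} is devoted to \eqref{eq:intro}, and Section \ref{sec:applications} gives examples and consequences.

\smallskip
\textbf{Notations:} We write $|\cdot|$ for Euclidean norms, for Lebesgue measure and for the total mass of a measure. The letters $c,C$ denote positive constants which may change from line to line. They may depend on the equation, on the times $a,b$ and on a fixed compact set $\ck$, but never on the target set $A$. We write $F\asymp G$ if $cG\le F\le CG$. Test functions $f$ are Borel and nonnegative.

\section{Preliminary material}\label{sec:prelim}

\subsection{The driving process}

Let $X=(X^1,\dots,X^d)$ be a continuous centered Gaussian process on $[0,T]$, with i.i.d.\ components and $X_0=0$. We realize it on its canonical space, with completed natural filtration $(\cf_t)$. Let $R$ be the covariance of one component, and let $\cf_{s,t}$ be generated by the increments of $X$ in $[s,t]$. The mixed variation of $R$ is
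\[
V_{1,\rho}(R;[s,t]^2)=\sup\Big(\sum_j\Big(\sum_i\big|\EE[(X^1_{t_{i+1}}-X^1_{t_i})(X^1_{t'_{j+1}}-X^1_{t'_j})]\big|\Big)^\rho\Big)^{1/\rho},
\]
where the supremum runs over all pairs of partitions of $[s,t]$.

\begin{hypothesis}\label{hyp:X}
There are $\rho\in[1,2)$, exponents $0<\alpha\le\beta<\frac12+\frac1{2\rho}$ and a continuous increasing function $\si:(0,T]\to(0,\infty)$ such that
\begin{equation}\label{eq:sigma}
c\,(u/u')^{\beta}\le\si(u)/\si(u')\le C\,(u/u')^{\alpha},\qquad 0<u\le u'\le T,
\end{equation}
and such that, for $0\le s<t\le T$,
\begin{align}
V_{1,\rho}(R;[s,t]^2)&\le C\,\si(t-s)^2,\label{eq:var}\\
\Var\big(X^1_t-X^1_s\,\big|\,\cf_{0,s}\vee\cf_{t,T}\big)&\ge c\,\si(t-s)^2.\label{eq:lnd}
\end{align}
\end{hypothesis}

This hypothesis is in force from now on. Condition \eqref{eq:lnd} is the non-determinism condition of \cite{CHLT,GeOT}, except that we require its rate to match \eqref{eq:var}. Fractional Brownian motion with $H\in(1/4,1)$ is covered, with $\si(u)=u^H$ (see Section \ref{sec:applications}).

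Let $\ch$ be the Cameron--Martin space of $X$. Define $q$ by $\frac1q=\frac12+\frac1{2\rho}$, and fix $p\in(2\rho,4)$ such that $\frac1p+\frac1q>1$. We shall use the following known results.

\begin{proposition}\label{prop:known}
Let $I\subset[0,T]$ be an interval. With constants independent of $I$:

\noindent\emph{(i)} Every $h\in\ch$ satisfies $\|h\|_{q\text{-}\mathrm{var};I}\le C\si(|I|)\|h\|_\ch$.

\noindent\emph{(ii)} $X$ has a canonical lift $\bX$ to a geometric $p$-rough path, and its homogeneous norm satisfies $\PP(\|\bX\|_{p\text{-}\mathrm{var};I}>u\,\si(|I|))\le Ce^{-cu^2}$ for $u\ge0$.

\noindent\emph{(iii)} For $\om$ in an $\ch$-invariant set of full measure and all $h\in\ch$, the rough path $\bX(\om+h)$ is the translate of $\bX(\om)$ by $h$, and
\[
\|\bX(\om+h)\|_{p\text{-}\mathrm{var};I}\le C\big(\|\bX(\om)\|_{p\text{-}\mathrm{var};I}+\|h\|_{q\text{-}\mathrm{var};I}\big).
\]
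\end{proposition}

Item (i) is the embedding theorem of \cite{FGGR}. Item (ii) is \cite[Theorem 15.33]{FV}, applied to $X/\si(|I|)$ on $I$. For item (iii) see \cite[Sections 9.4 and 15.8]{FV}. We always work on the set appearing in (iii).

The size of the noise on $I$ and its normalized size are defined by
\[
S_I=\|\bX\|_{p\text{-}\mathrm{var};I}+\si(|I|),\qquad N_I=S_I/\si(|I|)\ge1 .
\]
Note that $S_I$ increases with $I$, and that $N_I$ has Gaussian tails uniformly in $I$. By Proposition \ref{prop:known}, there is a constant $C_0\ge1$ such that
\begin{equation}\label{eq:shiftN}
N_I(\om+h)\le C_0N_I(\om)\qquad\text{if}\quad\|h\|_\ch\le1\quad\text{or}\quad\|h\|_{q\text{-}\mathrm{var};I}\le\si(|I|).
\end{equation}

For $I=[s,t]$, let $\ch_I$ be the space of $h\in\ch$ which vanish on $[0,s]$ and are constant on $[t,T]$. A shift by such a path changes the increments of $\bX$ only inside $I$. Let $\xi(h)$ be the Wiener integral of $h$, in a version satisfying $\xi(h)(\om+h')=\xi(h)(\om)+\langle h,h'\rangle_\ch$. If $h\in\ch_I$, then $\xi(h)$ is independent of $\cf_s$, and the Cameron--Martin formula gives
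\begin{equation}\label{eq:CM}
\EE[F\,|\,\cf_s]=\EE\big[F(\cdot+h)\,e^{-\xi(h)-\|h\|_\ch^2/2}\,\big|\,\cf_s\big],\qquad F\ge0 .
\end{equation}

Our only decorrelation estimate is the next lemma. Its proof combines Borell's inequality with the embedding of $\ch$, in the manner of \cite{CLL}.

\begin{lemma}\label{lem:count}
Let $\gamma=1+\frac1\rho-2\beta>0$. There is a constant $M$ with the following property. Let $I_1,\dots,I_L$ be intervals of the same length $u$, contained in an interval $J\subset[0,T]$ with $|J|\le Lu$. Suppose that no point is interior to more than two of them. Then
\[
\PP\big(\#\{i:N_{I_i}>M\}\ge L/4\big)\le e^{-cL^\gamma}.
\]
\end{lemma}

\begin{proof}
By Markov's inequality we can choose $M_0$, independent of the intervals, such that the event $G=\{\#\{i:N_{I_i}>M_0\}<L/8\}$ has probability at least $1/2$. The intervals split into two non-overlapping families. Hence Proposition \ref{prop:known}(i) and \eqref{eq:sigma} give
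\[
\sum_i\|h\|^q_{q\text{-}\mathrm{var};I_i}\le2\|h\|^q_{q\text{-}\mathrm{var};J}\le C\|h\|_\ch^qL^{\beta q}\si(u)^q .
\]
If $\|h\|_\ch\le r:=cL^{1/q-\beta}$ with $c$ small, then at most $L/8$ indices satisfy $\|h\|_{q\text{-}\mathrm{var};I_i}>\si(u)$. Set $M=C_0M_0$. By \eqref{eq:shiftN}, the event in the statement is disjoint from $G+\{h:\|h\|_\ch\le r\}$. By Borell's inequality \cite{Bo}, its probability is at most $e^{-r^2/2}$.
\end{proof}

\subsection{The vector fields}

For a word $w$ in the letters $1,\dots,d$, let $V_{[w]}$ be the corresponding iterated bracket and $|w|$ its length.

\begin{hypothesis}\label{hyp:V}
The fields $V_0,\dots,V_d$ belong to $C_b^\infty(\R^n;\R^n)$, and the brackets $V_{[w]}$ span $\R^n$ at every point. Moreover $V_0=\sum_{|w|\le k_0}b_wV_{[w]}$ with smooth functions $b_w$, where $k_0\ge1$ is an integer such that $u\le C\si(u)^{k_0}$ on $(0,T]$.
\end{hypothesis}

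This hypothesis is also in force from now on. The value $k_0=1$ is always admissible by \eqref{eq:sigma}, so the condition on $V_0$ is automatic when $V_1,\dots,V_d$ span $\R^n$ everywhere. Equation \eqref{eq:rde} has a unique solution $Z$ and generates a flow of diffeomorphisms. The derivatives of this flow and of its inverse are bounded in terms of the $p$-variation of the driver \cite[Chapters 10 and 11]{FV}.

Let $\dd(x,y)$ be the infimum of the times needed to go from $x$ to $y$ along curves $\dot x=\sum_{i\ge1}u_iV_i(x)$ with $|u|\le1$. This is a distance inducing the usual topology, and $|x-y|\le C\dd(x,y)$. Its open balls are denoted by $B(x,r)$, and $v(x,r)=|B(x,r)|$.

We fix a compact set $\ck=\ck_0\subset\R^n$, and let $\ck_1,\ck_2$ be its closed Euclidean neighborhoods of radii $1$ and $2$. Let $\BB$ be the open Euclidean unit ball. The following scaling theorem is due to Nagel, Stein and Wainger \cite{NSW}; see \cite[Section 2.2]{St} for this formulation.

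\begin{proposition}\label{prop:NSW}
There is $r_*\in(0,1]$ and, for $x\in\ck_2$ and $r\le r_*$, a smooth embedding $\Psi=\Psi_{x,r}:\BB\to B(x,r)$ with $\Psi(0)=x$, such that the following holds uniformly in $(x,r)$.

\noindent\emph{(i)} $|\det D\Psi|\asymp v(x,r)$ on $\BB$, and $v(x,2r)\le Cv(x,r)$.

\noindent\emph{(ii)} The map $\Psi$ and the pulled back fields $Y_i=\Psi^*(rV_i)$, $1\le i\le d$, are bounded in $C^k(\BB)$ for every $k$. The brackets of the $Y_i$ up to a fixed length span $\R^n$ uniformly on $\BB$.
\end{proposition}

Since the $Y_i$ are bounded, we have $B(x,c\delta r)\subset\Psi(\delta\BB)$ for $\delta\le1$. By Hypothesis \ref{hyp:V}, the field $Y_0=\Psi^*(r^{k_0}V_0)$ is also bounded in every $C^k(\BB)$. Finally, (i) and the bound $v(x,r)\le Cr^n$ yield an exponent $\theta$ such that
\begin{equation}\label{eq:doubling}
v(x,r')\le C(r'/r)^\theta\,v(x,r),\qquad x\in\ck_2,\quad0<r\le r' .
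\end{equation}
In particular $v(x,r)\ge cr^\theta$ for $x\in\ck_2$ and $r\le1$.

\section{Local bounds for the density}\label{sec:density}

We need a lower bound for the density of $Z_t$ conditionally on the past, and an upper bound in the presence of a weight depending on the whole noise. Both follow by varying the noise in finitely many directions along which the solution map is a submersion. This idea is classical in the study of positivity of densities (see e.g.\ \cite{BL}). Here it has to be implemented uniformly over all scales.

\subsection{A finite dimensional perturbation}

\begin{lemma}\label{lem:local}
There exist $\eta\in(0,1)$, an integer $D$, a cube $\cu\subset\R^D$ with center $u_*$ and, for each $I=[s,t]\subset[0,T]$, a linear map $g_I:\R^D\to\ch_I$ with $\|g_I(u)\|_\ch\le C|u|/\si(|I|)$, such that the following holds. If $r\le r_*$, $x=Z_s(\om)\in\ck_2$ and $S_I(\om)\le\eta r$, then $Z(\om)$ stays in $B(x,r)$ during $I$, and for every $f$
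\begin{equation}\label{eq:local}
\frac c{v(x,r)}\int_{B(x,\eta r)}f\ \le\ \int_\cu f\big(Z_t(\om+rg_I(u))\big)\,du\ \le\ \frac C{v(x,r)}\int_{B(x,r)}f .
\end{equation}
\end{lemma}

\begin{proof}
We divide the proof into three steps.

\noindent\emph{Step 1: Elementary shifts.}
Let $J=[s',t']$. Let $\zeta$ be the difference between $X^1_{t'}-X^1_{s'}$ and its conditional expectation given $\cf_{0,s'}\vee\cf_{t',T}$. The scalar Cameron--Martin path $\psi_J(\tau)=\EE[\zeta X^1_\tau]/\EE[\zeta^2]$ equals $0$ before $J$ and $1$ after $J$. By \eqref{eq:lnd} its norm is at most $C/\si(|J|)$. By Proposition \ref{prop:known}(i), its $q$-variation is therefore bounded by a constant $C_\psi\ge1$ independent of $J$.

\noindent\emph{Step 2: A control which is regular at all points and scales.}
Let $\mathcal Y$ be the closure in $C^\infty(\BB)$ of the set of systems $Y=(Y_1,\dots,Y_d)$ given by Proposition \ref{prop:NSW}. This set is compact, and all its elements satisfy the bracket condition. Choose $\delta>0$ such that $2n\delta C_\psi\|Y_i\|_\infty<1/4$ for all $Y\in\mathcal Y$ and all $i$.

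Let $Y\in\mathcal Y$. The standard proof of Chow's theorem \cite[Section 3.2]{ABB} provides letters $i_1,\dots,i_n$ such that the map
\[
(\tau_1,\dots,\tau_n)\mapsto e^{\tau_nY_{i_n}}\circ\dots\circ e^{\tau_1Y_{i_1}}(0)
\]
has an invertible differential at some point $\tau\in(-\delta,\delta)^n$. The same letters and times work in a neighborhood of $Y$, with a uniform bound on the inverse. Hence finitely many choices suffice for all of $\mathcal Y$. Turn each choice into a loop, with letters $(i_1,\dots,i_n,i_n,\dots,i_1)$ and times $(\tau_1,\dots,\tau_n,-\tau_n,\dots,-\tau_1)$. For every $Y\in\mathcal Y$, each loop acts as the identity near $0$. Concatenating all the loops, we get letters $(i_1,\dots,i_D)$ and a vector of times $u_*\in\R^D$. For every $Y\in\mathcal Y$, the map
\[
E_Y(u)=e^{u_DY_{i_D}}\circ\dots\circ e^{u_1Y_{i_1}}(0)
\]
satisfies $E_Y(u_*)=0$. Moreover, we can split the variables as $u=(u',u'')$ with $u'\in\R^n$, in a way depending on $Y$, so that $\Lambda=\partial_{u'}E_Y(u_*)$ satisfies $\|\Lambda^{-1}\|\le C$.

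Divide $I$ into $D$ equal consecutive intervals $I_1,\dots,I_D$, and set $g_I(u)=\sum_ju_j\psi_{I_j}e_{i_j}$, where $(e_i)$ is the canonical basis of $\R^d$. The bound on $\|g_I(u)\|_\ch$ follows from Step 1 and \eqref{eq:sigma}.

\noindent\emph{Step 3: Adding the noise.}
In the chart $\Psi_{x,r}$, the path $Z(\om+rg_I(u))$ solves on $I$ the equation
\begin{equation}\label{eq:chart}
dy_\tau=Y_0(y_\tau)\frac{d\tau}{r^{k_0}}+\sum_{i=1}^dY_i(y_\tau)\frac{dX^i_\tau(\om)}r+\sum_{j=1}^Du_jY_{i_j}(y_\tau)\,d\psi_{I_j}(\tau),\qquad y_s=0 .
\end{equation}
We multiply the fields by a fixed cutoff, supported in $\BB$ and equal to $1$ on $\frac34\BB$. Let $G(u)=y_t$ be the endpoint of the resulting solution.

If the first two drivers in \eqref{eq:chart} are removed, the solution follows the flows of the $Y_{i_j}$ one after the other. It stays in $\frac14\BB$ when $u=u_*$. For $u$ in a fixed neighborhood of $u_*$, it stays in $\frac12\BB$ and ends at $E_Y(u)$.

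The first two drivers have variation norms at most $C\eta$, because $S_I\le\eta r$ and $|I|\le C\si(|I|)^{k_0}$. The Young pairing and the It\^o--Lyons map are uniformly continuous on bounded sets \cite[Section 9.4 and Chapter 10]{FV}. Therefore, as $\eta\to0$, the solutions with and without these two drivers become uniformly close, uniformly in all the data. For small $\eta$ the cutoff is thus never reached. The same argument with $u=0$ shows that $Z(\om)$ stays in $B(x,r)$. Treating $u$ as an additional initial condition, we also see that $G$ is uniformly bounded in $C^2$. By interpolation, $G-E_Y$ is uniformly small in $C^1$ near $u_*$.

Choose the cube $\cu$, and then $\eta$, so small that $\|\partial_{u'}G-\Lambda\|\le1/(2\|\Lambda^{-1}\|)$ on $\cu$. On every slice of $\cu$, the map $u'\mapsto G(u',u'')$ is then injective, with Jacobian determinant comparable to $1$ in absolute value. Its image contains a ball of fixed radius $2c_1$ centered at $G(u_*',u'')$. If $\eta$ is small and $u''$ lies in a fixed small neighborhood of $u''_*$, this ball contains $c_1\BB$. Fubini's theorem now gives
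\[
c\int_{c_1\BB}f\circ\Psi\le\int_\cu f(\Psi(G(u)))\,du\le C\int_\BB f\circ\Psi .
\]
We conclude by Proposition \ref{prop:NSW}(i), after decreasing $\eta$ so that $B(x,\eta r)\subset\Psi(c_1\BB)$.
\end{proof}

Fix $s_*\in(0,\eta r_*]$ so small that the Euclidean oscillation of $Z$ on $I$ is at most $1$ whenever $S_I\le s_*$. Taking $r=S_I/\eta$ in Lemma \ref{lem:local}, we obtain for $j=0,1$ the implication
\begin{equation}\label{eq:diam}
S_I\le s_*,\ \ Z(I)\cap\ck_j\neq\emptyset\quad\Longrightarrow\quad Z(I)\subset\ck_{j+1},\ \ \operatorname{diam}_\dd Z(I)\le2S_I/\eta .
\end{equation}
Since $\dd$ is bounded on $\ck_1\times\ck_1$, it follows that
\begin{equation}\label{eq:displacement}
\dd(Z_s,Z_t)\le CS_{[s,t]}\qquad\text{whenever }Z_s,Z_t\in\ck_1 .
\end{equation}

\subsection{Conditional lower bounds}

\begin{proposition}\label{prop:lower}
Let $\lambda>0$, $I=[s,t]$ and $0<r\le s_*\wedge\lambda\si(|I|)$. There is $c_\lambda>0$, independent of $I$ and $r$, such that on the event $\{Z_s\in\ck_2\}$ we have
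\[
\EE[f(Z_t)\,|\,\cf_s]\ge c_\lambda\,\frac{\PP(S_I\le r\,|\,\cf_s)^2}{v(Z_s,r)}\int_{B(Z_s,r)}f .
\]
\end{proposition}

\begin{proof}
Set $h_u=(r/\eta)g_I(u)$ and $\Xi=\sup_{u\in\cu}(\xi(h_u)+\frac12\|h_u\|^2_\ch)$. The variable $\Xi$ is independent of $\cf_s$, and $\EE[e^\Xi]\le C_\lambda$. Apply \eqref{eq:CM} with $h=h_u$ and average over $u\in\cu$. On the event $\{S_I\le r\}$ we use \eqref{eq:local} with the radius $r/\eta$. Together with \eqref{eq:doubling}, this gives
\[
\EE[f(Z_t)\,|\,\cf_s]\ge\frac{c\,\EE[e^{-\Xi}\1_{\{S_I\le r\}}\,|\,\cf_s]}{v(Z_s,r)}\int_{B(Z_s,r)}f .
\]
By the Cauchy--Schwarz inequality, $\PP(S_I\le r\,|\,\cf_s)^2\le\EE[e^\Xi]\,\EE[e^{-\Xi}\1_{\{S_I\le r\}}\,|\,\cf_s]$.
\end{proof}

\begin{corollary}\label{cor:positive}
Let $0<a<b<T$. Then $\EE[f(Z_t)]\ge c\int_{\ck_1}f$ for all $t\in[a,b]$.
\end{corollary}

\begin{proof}
Let $t\in[a,b]$ and let $y$ belong to the support of the law of $Z_t$. Since $\ck$ is arbitrary, Proposition \ref{prop:lower} applies to starting points in $B(y,r/2)$ for some small $r>0$. By continuity of the paths, for small $\delta>0$ the event
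\[
\{Z_{t-2\delta}\in B(y,r/2),\ S_{[t-2\delta,t+\delta]}\le r\}
\]
has positive probability. Proposition \ref{prop:lower} with $s=t-2\delta$ and $\lambda=r/\si(\delta)$ thus yields
\[
\EE[f(Z_{t'})]\ge c_{t,y}\int_{B(y,r/2)}f\qquad\text{for }|t'-t|\le\delta .
\]
In particular the support of the law of $Z_t$ is open. Being closed, it equals $\R^n$. The last display therefore holds around every point $(t,y)$, and we conclude by compactness of $[a,b]\times\ck_1$.
\end{proof}

\subsection{Weighted upper bounds}

\begin{proposition}\label{prop:upper}
There is $\ell_*>0$ such that, for each interval $J=[t-\ell,t]\subset[0,T]$ with $0<\ell\le\ell_*$, there is a random variable $\Theta_J\ge0$ with the following properties.

\noindent\emph{(i)} All moments of $\Theta_J$ are bounded uniformly in $J$. If $h$ is constant on $J$ and $\|h\|_\ch\le1$, then $\Theta_J(\om+h)\le3\Theta_J(\om)$.

\noindent\emph{(ii)} Let $W,\overline W\ge0$ be random variables such that $W(\om+h)\le\overline W(\om)$ for all $h$ in the unit ball of $\ch_J$. Then for $f$ supported in $\ck_1$,
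\[
\EE[f(Z_t)\,W]\le\EE[\Theta_J\overline W]\int\frac{f(y)}{v(y,\si(\ell))}\,dy .
\]
\end{proposition}

\begin{proof}
For an interval $I$, set $r_I=C_0M\si(|I|)/\eta$ and $h_I=r_Ig_I(u_*)$, where $M$ is the constant of Lemma \ref{lem:count}. Then $\|h_I\|_\ch\le C$. We call $I$ \emph{regular} for $\om$ if $N_I(\om-h_I)\le M$. This event depends only on the increments of the noise in $I$. Choose $\ell_*$ such that $C_0M\si(\ell_*)\le s_*$.

\noindent\emph{Step 1: Regular intervals are frequent.}
Consider $L$ consecutive intervals $I_i=[s_i,s_{i+1}]$ of equal length. Set
\[
\pi_i=\PP(N_{I_i}\le M\,|\,\cf_{s_i}),\qquad\pi_i'=\PP(I_i\text{ is regular}\,|\,\cf_{s_i}).
\]
Formula \eqref{eq:CM} with $h=h_{I_i}$ and the Cauchy--Schwarz inequality give $\pi_i'\ge c\pi_i^2$. By Lemma \ref{lem:count}, at least $3L/4$ of the intervals satisfy $N_{I_i}\le M$, except with probability $e^{-cL^\gamma}$. By Azuma's inequality we then have $\sum_i\pi_i\ge L/2$, and hence $\sum_i\pi_i'\ge cL$, except with an additional probability $e^{-cL}$. A second application of Azuma's inequality gives
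\begin{equation}\label{eq:regular}
\PP(\text{no }I_i\text{ is regular})\le Ce^{-cL^{\gamma\wedge1}} .
\end{equation}

\noindent\emph{Step 2: Choice of a scale.}
For $m\ge0$ let $J_m=[t-2^{-m}\ell,t]$. Divide the left half of $J_m$ into $2^m$ equal intervals, which we call $m$-blocks. Let $G_m$ be the event that some $m$-block is regular. Set
\[
E_m=G_m\cap\{S_{J_m}\le\si(\ell)\},\qquad F_{m+1}=G_m^c\cup\{C_0S_{J_m}>\si(\ell)\},
\]
together with $E_{-1}=\emptyset$ and $F_0=\Omega$. By \eqref{eq:regular}, \eqref{eq:sigma} and the Gaussian tail of $N_{J_m}$, there is $\gamma'>0$ such that
\begin{equation}\label{eq:Fm}
\PP(E_{m-1}^c)\le\PP(F_m)\le C\exp(-c2^{\gamma'm}).
\end{equation}
Thus almost surely some $E_m$ occurs. Considering the first such $m$, we get
\begin{equation}\label{eq:split}
\EE[f(Z_t)W]\le\sum_{m\ge0}\ \sum_{I\ m\text{-block}}\EE\big[\Phi_{I}\,W\,\1_{E_{m-1}^c}\big],
\qquad\Phi_I=f(Z_t)\1_{\{I\text{ regular},\ S_{J_m}\le\si(\ell)\}} .
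\end{equation}

Let $\cu_0$ be a fixed cube centered at $0$, so small that $u_*+\cu_0\subset\cu$ and $\|r_Ig_I(u)\|_\ch\le1$ for all $u\in\cu_0$ and all $I$. Set $\Xi_I=\sup_{u\in\cu_0}|\xi(r_Ig_I(u))|$. If $I$ is an $m$-block, a shift in $\ch_I$ does not affect $G_{m-1}$. Hence, by \eqref{eq:shiftN}, the relation $\om+r_Ig_I(u)\in E_{m-1}^c$ with $u\in\cu_0$ implies $\om\in F_m$. Averaging \eqref{eq:CM} over $\cu_0$, we obtain
\begin{equation}\label{eq:average}
\EE\big[\Phi_IW\1_{E_{m-1}^c}\big]\le C\,\EE\Big[e^{\Xi_I}\,\overline W\,\1_{F_m}\int_{\cu_0}\Phi_I(\cdot+r_Ig_I(u))\,du\Big].
\end{equation}

\noindent\emph{Step 3: The inner integral.}
Write $I=[s',t']$. Fix $\om$ for which the inner integrand in \eqref{eq:average} is not identically zero. The point $x=Z_{s'}(\om)$ and the flow $\varphi$ of the equation from time $t'$ to time $t$ are unchanged by the shifts. We have $S_{[t',t]}\le\si(\ell)$, so $|\det D\varphi|\ge c$. By \eqref{eq:diam}, $x$ belongs to $\ck_2$, and whenever the integrand is nonzero the endpoint lies in $B'=B(x,3\si(\ell)/\eta)$.

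Since $I$ is regular for one of the shifted paths, \eqref{eq:shiftN} gives $N_I(\om-h_I)\le C_0M$. This means that $S_I(\om-h_I)\le\eta r_I$. We may therefore apply the upper bound in \eqref{eq:local} to the path $\om-h_I$, the radius $r_I$ and the function $(f\1_{B'})\circ\varphi$. It follows that
\[
\int_{\cu_0}\Phi_I(\om+r_Ig_I(u))\,du\le\frac C{v(x,r_I)}\int_{B'}f\le C^{m+1}\int\frac{f(y)}{v(y,\si(\ell))}\,dy .
\]
The last inequality uses \eqref{eq:doubling} and $r_I\ge c4^{-m}\si(\ell)$. In view of \eqref{eq:split} and \eqref{eq:average}, item (ii) holds with
\[
\Theta_J=\sum_{m\ge0}C^{m+1}\1_{F_m}\sum_{I\ m\text{-block}}e^{\Xi_I}.
\]
The moment bounds follow from \eqref{eq:Fm} and H\"older's inequality. A shift as in (i) leaves each $F_m$ unchanged and changes each $\Xi_I$ by at most $1$. This completes the proof.
\end{proof}

Let us record the case of a fixed length $\ell=a\wedge\ell_*$, where $a>0$. For $t\in[a,T]$, for $W,\overline W$ as in (ii) and for $f$ supported in $\ck_1$, we have
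\begin{equation}\label{eq:onepoint}
\EE[f(Z_t)\,W]\le C\,\|\overline W\|_{L^2}\int f .
\end{equation}

\section{Hitting probabilities}\label{sec:hitting}

\begin{definition}
Let $K$ be the kernel defined in \eqref{eq:intro}. The capacity of a Borel set $A\subset\R^n$ is
\[
\Capa_K(A)=\Big(\inf_\nu\iint K(x,y)\,\nu(dx)\,\nu(dy)\Big)^{-1},
\]
where $\nu$ ranges over the probability measures with compact support in $A$.
\end{definition}

We can now state our main result.

\begin{theorem}\label{thm:main}
Assume Hypotheses \ref{hyp:X} and \ref{hyp:V}, and let $Z$ be the solution to \eqref{eq:rde}. Let $0<a<b<T$, and let $\ck\subset\R^n$ be compact. There are constants $c,C>0$ such that for every Borel set $A\subset\ck$,
\begin{equation}\label{eq:main}
c\,\Capa_K(A)\le\PP\big(Z([a,b])\cap A\neq\emptyset\big)\le C\,\Capa_K(A).
\end{equation}
In particular, a Borel set $A\subset\R^n$ is almost surely avoided by $(Z_t)_{0<t<T}$ if and only if $\Capa_K(A)=0$.
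\end{theorem}

The hitting probability of a random compact set is a Choquet capacity. Both quantities in \eqref{eq:main} are therefore suprema over compact subsets of $A$, and we assume from now on that $A$ is compact and nonempty.

\subsection{Global strategy}

The lower bound is proved in Section \ref{sec:second} by the usual second moment method. For the upper bound, we construct in Section \ref{sec:tree} a measure $\mu$ whose mass is controlled by the capacity of $A$, and whose potential is bounded below on $A$. We then consider the time spent by $Z$ in a regularization of $\mu$, whose expectation is at most $C|\mu|$. As in the Markov case \cite{BPP}, it suffices to bound the conditional expectation of this occupation time from below, once $A$ has been hit.

The potential of $\mu$ is a sum over scales. Proposition \ref{prop:lower} recovers the term of a given scale, provided the noise is likely to have its typical size at this scale. Such a selection of favorable scales also underlies Talagrand's method \cite{Ta}. Here we need the favorable scales to carry a fixed proportion of the potential, at a random time and a random point. This is established in Section \ref{sec:exceptional}, and the proof is completed in Section \ref{sec:conclusion}.

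\subsection{The lower bound}\label{sec:second}

\begin{lemma}\label{lem:twopoint}
For $x,y\in\ck$, $a\le s<t\le b$ and all $r$ smaller than a fixed constant,
\[
\PP\big(Z_s\in B(x,r),\,Z_t\in B(y,r)\big)\le\frac{C\,v(x,r)\,v(y,r)}{v\big(x,\dd(x,y)+\si(t-s)\big)} .
\]
\end{lemma}

\begin{proof}
Take $r$ so small that both balls lie in $\ck_1$. Set $\delta=\si(t-s)$ and $r'=\dd(x,y)+\delta$. If $r'\le4r$, then $v(x,r')\le Cv(y,r)$ and the claim follows from \eqref{eq:onepoint} with $W=1$.

Suppose that $r'>4r$. On the event considered we have $r'\le2(\dd(Z_s,Z_t)+\delta)$, so that $N_{[s,t]}\ge cr'/\delta$ by \eqref{eq:displacement}. Apply Proposition \ref{prop:upper} at time $t$, with $\ell=(t-s)\wedge\ell_*$, $f=\1_{B(y,r)}$ and
\[
W=\1_{B(x,r)}(Z_s)\1_{\{N_{[s,t]}\ge cr'/\delta\}},\qquad\overline W=\1_{B(x,r)}(Z_s)\1_{\{C_0N_{[s,t]}\ge cr'/\delta\}} .
\]
For $y'\in B(y,r)$, inequality \eqref{eq:doubling} gives $v(x,r')\le C(r'/\delta)^\theta v(y',\si(\ell))$. The probability is thus at most
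\[
C\,\frac{v(y,r)}{v(x,r')}\,\EE\big[\1_{B(x,r)}(Z_s)\,\Theta_JN_{[s,t]}^\theta\big].
\]
We now apply \eqref{eq:onepoint} at time $s$ with $W=\Theta_JN^\theta_{[s,t]}$. The shifts involved are constant on $[s,t]$, so we may take $\overline W=3W$. Hence the last expectation is at most $Cv(x,r)$.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{eq:main}]
Let $\nu$ be a probability measure on $A$, and set
\[
\co_r=\int_a^b\int_A\frac{\1_{B(x,r)}(Z_t)}{v(x,r)}\,\nu(dx)\,dt .
\]
For small $r$, Corollary \ref{cor:positive} gives $\EE[\co_r]\ge c$, and Lemma \ref{lem:twopoint} gives $\EE[\co_r^2]\le C\iint K\,d\nu\,d\nu$. Therefore $Z([a,b])$ comes within distance $r$ of $A$ with probability at least $c(\iint K\,d\nu\,d\nu)^{-1}$. It remains to let $r\to0$ and to optimize over $\nu$.
\end{proof}

\subsection{A discrete equilibrium measure}\label{sec:tree}

Choose a small $\ell_0\le T-b$ such that $(b-a)/\ell_0$ is an integer. How small it must be does not depend on $A$, and is specified in Section \ref{sec:conclusion}. Set
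\[
\ell_k=2^{-k}\ell_0,\qquad r_k=\si(\ell_k).
\]

Fix a depth $m\ge1$. No constant below depends on $m$. For $0\le k\le m$, let $P_k$ be a maximal $r_k$-separated subset of $(A,\dd)$. Attach each point of $A$ to a nearest point of $P_m$, and each point of $P_{k+1}$ to a nearest point of $P_k$, breaking ties by a fixed order. A \emph{cell of level $k$} is a nonempty set $Q$ consisting of all points of $A$ which descend from a given point $x_Q\in P_k$. The cells form nested Borel partitions of $A$. Cells of different levels are regarded as distinct, and $Q_k(x)$ denotes the cell of level $k$ containing $x$. Since $\sum_{i\ge k}r_i\le Cr_k$ by \eqref{eq:sigma}, a cell of level $k$ satisfies
\begin{equation}\label{eq:cell}
Q\subset B(x_Q,C_1r_k),
\end{equation}
with $C_1$ independent of $\ell_0$. We give such a cell the weight $w(Q)=\ell_k/v(x_Q,r_k)$.

Let $e_m$ be the minimum of $\sum_Qw(Q)\nu(Q)^2$ over the probability measures $\nu$ on $P_m$, where the sum runs over all cells of levels $0,\dots,m$. Let $\nu_m$ be a minimizer. Perturbing $\nu_m$ towards a Dirac mass gives
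\begin{equation}\label{eq:euler}
\sum_{k=0}^mw(Q_k(x))\,\nu_m(Q_k(x))\ge e_m\qquad\text{for all }x\in A .
\end{equation}
The comparison with the continuous capacity follows an argument of Pemantle and Peres \cite{PP}.

\begin{lemma}\label{lem:capacity}
We have $\inf_m e_m^{-1}\le C\,\Capa_K(A)$.
\end{lemma}

\begin{proof}
We may assume that $e=\sup_me_m$ is finite. Let $\phi(u)=\min(1,(2-u)_+)$, and consider the continuous kernels
\[
K_k(x,y)=\frac{\ell_k\,\phi(\dd(x,y)/r_k)}{\int\phi(\dd(x,y')/r_k)\,dy'} .
\]
Their denominators are comparable to $v(x,r_k)$. We claim that $K\le C(1+\sum_{k\ge0}K_k)$ on $\ck\times\ck$. This is clear if $\dd(x,y)>r_0$. If $r_{k+1}<\dd(x,y)\le r_k$, split the integral defining $K$ at the points $\ell_k,\dots,\ell_0$. The piece over $[0,\ell_k]$ is at most $CK_k$, the piece over $[\ell_i,\ell_{i-1}]$ is at most $CK_i$, and the piece over $[\ell_0,T]$ is bounded. The case $x=y$ is the same, with $k=\infty$.

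Let $k\le m$. By \eqref{eq:doubling} and \eqref{eq:cell}, a cell of level $k$ lies within distance $2r_k$ of a bounded number of cells of the same level, and their weights are comparable. Using $2\nu_m(Q)\nu_m(Q')\le\nu_m(Q)^2+\nu_m(Q')^2$, we get
\[
\iint K_k\,d\nu_m\,d\nu_m\le C\sum_{Q\text{ of level }k}w(Q)\nu_m(Q)^2 .
\]
There are boundedly many cells of level $0$, so we also have $e_m\ge c$. Let $\nu$ be a weak limit point of $(\nu_m)$. It is a probability measure on $A$, and $\iint(1+\sum_{k\le k'}K_k)\,d\nu\,d\nu\le Ce$ for every $k'$. Hence $\iint K\,d\nu\,d\nu\le Ce$.
\end{proof}

We now set
\[
\mu=\frac{8\,\nu_m}{e_m},\qquad \kappa(Q)=w(Q)\mu(Q),\qquad U(x)=\sum_{k=0}^m\kappa(Q_k(x)).
\]
By \eqref{eq:euler}, the potential $U$ is at least $8$ on $A$. By Lemma \ref{lem:capacity}, the upper bound in \eqref{eq:main} reduces to the estimate
\begin{equation}\label{eq:goal}
\PP\big(Z([a,b])\cap A\neq\emptyset\big)\le C|\mu| .
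\end{equation}

\subsection{Estimates for exceptional scales}\label{sec:exceptional}

Partition $[a,b]$ into intervals of length $\ell_k$, closed on the right and, except for the first one, open on the left. We call them intervals of level $k$, and write $I_k(t)$ for the one containing $t$. For such an interval $I$, let $\tilde I$ be the closed interval with the same left endpoint and twice the length. We say that the level $k$ is \emph{exceptional at time $t$} if $N_{\tilde I_k(t)}>C_0M$.

We first show that, for most times $t$, the noise is large at fewer than half of any prescribed levels.

\begin{lemma}\label{lem:scales}
Let $\Gamma$ be a set of $L\ge0$ levels. Let $E_{\Gamma,t}$ be the event that $N_{\tilde I_k(t)}>M$ for at least $L/2$ levels $k\in\Gamma$. Then
\[
\int_a^b\PP(E_{\Gamma,t})\,dt\le Ce^{-c\sqrt L}.
\]
\end{lemma}

\begin{proof}
We may assume that $L$ is large. Let $\Delta=\lceil\sqrt L\rceil$. List $\Gamma$ in increasing order, and split it into $\Delta$ subsequences according to the position modulo $\Delta$. Each subsequence has at least $\sqrt L/2$ terms, and its gaps are at least $\Delta$. On $E_{\Gamma,t}$, the inequality $N_{\tilde I_k(t)}>M$ holds for at least half of the terms of some subsequence.

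Fix a subsequence $k_1<\dots<k_{L'}$, and let $\chi_i(t)$ be the indicator of $\{N_{\tilde I_{k_i}(t)}>M\}$. For $i\ge2$, let $\bar\chi_i(t)$ be the average of $\chi_i$ over the interval $I_{k_{i-1}}(t)$. This average involves at least $2^\Delta$ intervals of level $k_i$. Lemma \ref{lem:count}, applied to their doubles, gives for each $t$
\begin{equation}\label{eq:avg}
\PP\big(\bar\chi_i(t)\ge1/4\big)\le\exp(-c2^{\gamma\Delta}).
\end{equation}
Now freeze the noise, and let $t$ be uniformly distributed on $[a,b]$. The variables $\chi_i-\bar\chi_i$ are then bounded martingale differences for the filtration generated by our partitions. By Azuma's inequality,
\begin{equation}\label{eq:azuma}
\Big|\Big\{t:\sum_{i=2}^{L'}(\chi_i(t)-\bar\chi_i(t))\ge\frac{L'}4-1\Big\}\Big|\le Ce^{-cL'} .
\end{equation}
If $\sum_i\chi_i(t)\ge L'/2$, then either $\bar\chi_i(t)\ge1/4$ for some $i$, or $t$ belongs to the set in \eqref{eq:azuma}. Summing over the subsequences and using \eqref{eq:avg}, we bound the integral in the statement by $CL\exp(-c2^{\gamma\Delta})+C\Delta e^{-c\sqrt L}$.
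\end{proof}

The weighted density bound shows that this gain persists when the path is required to visit a small set.

\begin{lemma}\label{lem:first}
Let $Q$ be a cell of level $k$, and let $\Gamma\subset\{0,\dots,k\}$ have $L\ge0$ elements. Let $\cb(Q,\Gamma)$ be the event that, for some $t\in[a,b]$, we have $Z_t\in Q$ and at least $L/2$ levels of $\Gamma$ are exceptional at time $t$. Then
\[
\PP(\cb(Q,\Gamma))\le\frac{C\,e^{-c\sqrt L}}{w(Q)} .
\]
\end{lemma}

\begin{proof}
Let $I$ be an interval of level $k$, with left endpoint $s$. The event $E_{\Gamma,t}$ is the same for all $t\in I$, and we denote it by $\overline E_I$. Similarly, let $E_I\subset\overline E_I$ be the event that at least $L/2$ levels of $\Gamma$ are exceptional at the times of $I$. By \eqref{eq:shiftN}, if $\om+h\in E_I$ and $\|h\|_\ch\le1$, then $\om\in\overline E_I$.

Suppose that $Z$ visits $Q$ during $I$, that $S_I\le s_*$, and that $i\le N_I<i+1$ for an integer $i\ge1$. Then $Z_s\in\ck_1\cap B(x_Q,Cir_k)$ by \eqref{eq:diam} and \eqref{eq:cell}. We apply \eqref{eq:onepoint} at time $s$, with
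\[
W=\1_{E_I}\1_{\{N_I\ge i\}},\qquad\overline W=\1_{\overline E_I}\1_{\{C_0N_I\ge i\}} .
\]
By \eqref{eq:doubling} and the Cauchy--Schwarz inequality, we obtain
\[
\PP\big(Z(I)\cap Q\neq\emptyset,\ S_I\le s_*,\ E_I\big)\le C\sum_{i\ge1}i^\theta\,v(x_Q,r_k)\,e^{-ci^2}\,\PP(\overline E_I)^{1/4}.
\]
On the other hand, $\PP(S_I>s_*,\,E_I)\le Ce^{-c/r_k^2}\,\PP(\overline E_I)^{1/2}$, and $e^{-c/r_k^2}\le Cr_k^\theta\le Cv(x_Q,r_k)$. Summing over $I$ and using Jensen's inequality, we end up with
\[
\PP(\cb(Q,\Gamma))\le C\,\frac{v(x_Q,r_k)}{\ell_k}\sum_I\ell_k\,\PP(\overline E_I)^{1/4}
\le\frac C{w(Q)}\Big(\int_a^b\PP(E_{\Gamma,t})\,dt\Big)^{1/4}.
\]
Lemma \ref{lem:scales} now gives the claim.
\end{proof}

The following proposition is the key step in the proof.

\begin{proposition}\label{prop:key}
There is an event $\cb$ with $\PP(\cb)\le C|\mu|$, outside which every $t\in[a,b]$ with $Z_t\in A$ satisfies
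\begin{equation}\label{eq:key}
\sum_{k=0}^m\kappa(Q_k(Z_t))\,\1_{\{k\text{ is not exceptional at time }t\}}\ge\frac{U(Z_t)}8 .
\end{equation}
\end{proposition}

\begin{proof}
We call a cell $Q$ \emph{heavy} if $\kappa(Q)>1$. For $j\ge0$, we say that $Q$ is of \emph{class $j$} if $2^{-j-1}<\kappa(Q)\le2^{-j}$. For a cell $Q$ of class $j$, let $\Gamma(Q)$ be the set of levels of its ancestors of class $j$, including $Q$ itself. The cardinality of $\Gamma(Q)$ is called the \emph{rank} of $Q$. Of two distinct cells with the same class and the same rank, neither is an ancestor of the other. Such cells are therefore disjoint.

\noindent\emph{Step 1: The event $\cb$.}
Let $\cb$ be the union of the following events:
\begin{itemize}
\item $\cb(Q,\emptyset)$, for all heavy cells $Q$ with no heavy strict ancestor;
\item $\cb(Q,\Gamma(Q))$, for all $j\ge0$ and all cells $Q$ of class $j$ and rank at least $2^{j/2}$.
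\end{itemize}
The cells in the first family are disjoint and satisfy $1/w(Q)\le\mu(Q)$. A cell of class $j$ satisfies $1/w(Q)\le2^{j+1}\mu(Q)$. Using Lemma \ref{lem:first}, and disjointness for each class and rank, we get
\[
\PP(\cb)\le C|\mu|\Big(1+\sum_{j\ge0}2^{j}\sum_{L\ge2^{j/2}}e^{-c\sqrt L}\Big)\le C|\mu| .
\]

\noindent\emph{Step 2: Proof of \eqref{eq:key}.}
Suppose that $\cb$ does not occur and that $x=Z_t\in A$. Then no cell containing $x$ is heavy. Let $L_j$ be the number of cells of class $j$ containing $x$, so that $U(x)\le\sum_j2^{-j}L_j$. If $L_j\ge2^{j/2}$, the deepest of these cells has rank $L_j$ and appears in the definition of $\cb$. Hence more than half of the corresponding levels are not exceptional at time $t$. In all cases, the number of these levels which are not exceptional is at least $(L_j-2^{j/2})/2$. The left side of \eqref{eq:key} is thus at least
\[
\sum_{j\ge0}2^{-j-1}\,\frac{L_j-2^{j/2}}2\ge\frac{U(x)-4}4\ge\frac{U(x)}8,
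\]
where we have used $\sum_j2^{-j/2}<4$ and $U(x)\ge8$.
\end{proof}

\subsection{The upper bound}\label{sec:conclusion}

\begin{proof}[Proof of \eqref{eq:goal}]
We take $\ell_0$ so small that $B(x,r_0)\subset\ck_1$ for $x\in\ck$. Set
\[
f=\sum_{Q\text{ of level }m}\mu(Q)\,\frac{\1_{B(x_Q,r_m)}}{v(x_Q,r_m)},\qquad\co=\int_a^{b+\ell_0}f(Z_u)\,du .
\]
Since $\int f=|\mu|$, inequality \eqref{eq:onepoint} gives $\EE[\co]\le C|\mu|$.

Let $\tau=\inf\{t\in[a,b]:Z_t\in A\}$, with $\inf\emptyset=\infty$. For each right endpoint $t$ of an interval of level $m$, let $\Omega_t=\{\tau\in I_m(t)\}$. These events partition $\{\tau\le b\}$, and $\Omega_t\in\cf_t$. On $\Omega_t$, the time $\tau$ and the cells $Q_k=Q_k(Z_\tau)$ are $\cf_t$-measurable, and $I_k(\tau)=I_k(t)$ for all $k\le m$. Set
\[
\pi_k=\PP(k\text{ is not exceptional at time }t\,|\,\cf_t).
\]

\noindent\emph{Step 1: Contribution of one scale.}
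We claim that on $\Omega_t$, for $0\le k\le m$,
\begin{equation}\label{eq:onescale}
\EE\Big[\int_{t+\ell_k/2}^{t+\ell_k}f(Z_u)\,du\,\Big|\,\cf_t\Big]\ge c\,\pi_k^2\,\kappa(Q_k).
\end{equation}
Indeed, $[\tau,t+\ell_k]$ is contained in $\tilde I_k(t)$. If $k$ is not exceptional, then
\[
S_{[\tau,t+\ell_k]}\le C_0M\si(2\ell_k)\le C_2r_k ,
\]
with $C_2$ independent of $\ell_0$. Set $\lambda=2C_1+2C_2/\eta+1$. Our last requirement on $\ell_0$ is that $\lambda r_0\le s_*$.

The event $\{S_{[\tau,t]}\le C_2r_k\}\cap\Omega_t$ belongs to $\cf_t$, so it holds almost surely on $\Omega_t\cap\{\pi_k>0\}$. There, \eqref{eq:diam} gives $Z_t\in\ck_1$ and $\dd(Z_\tau,Z_t)\le2C_2r_k/\eta$. A cell $Q$ of level $m$ contains its center $x_Q$. By \eqref{eq:cell}, the ball $B(Z_t,\lambda r_k)$ therefore contains $B(x_Q,r_m)$ for all such cells $Q\subset Q_k$. Consequently
\[
\int_{B(Z_t,\lambda r_k)}f\ge\mu(Q_k),\qquad v(Z_t,\lambda r_k)\le Cv(x_{Q_k},r_k).
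\]
For $u\in[t+\ell_k/2,t+\ell_k]$ we have $\lambda r_k\le C\si(u-t)$, and $\PP(S_{[t,u]}\le\lambda r_k\,|\,\cf_t)\ge\pi_k$. Proposition \ref{prop:lower} with $r=\lambda r_k$ thus yields
\[
\EE[f(Z_u)\,|\,\cf_t]\ge c\,\pi_k^2\,\frac{\mu(Q_k)}{v(x_{Q_k},r_k)} .
\]
Integrating in $u$ proves \eqref{eq:onescale}.

\noindent\emph{Step 2: Summation over the scales.}
Take conditional expectations in \eqref{eq:key}, evaluated at time $\tau$. On $\Omega_t$ this gives
\[
\sum_k\pi_k\,\kappa(Q_k)\ge\frac{U(Z_\tau)}8\,\PP(\cb^c\,|\,\cf_t).
\]
The time intervals in \eqref{eq:onescale} do not overlap. Using the Cauchy--Schwarz inequality and $\sum_k\kappa(Q_k)=U(Z_\tau)\ge8$, we obtain on $\Omega_t$
\[
\EE[\co\,|\,\cf_t]\ge c\sum_k\pi_k^2\,\kappa(Q_k)\ge\frac c8\,\PP(\cb^c\,|\,\cf_t)^2\ge\frac c8\big(1-2\,\PP(\cb\,|\,\cf_t)\big).
\]
We integrate over $\Omega_t$ and sum over $t$. This gives
\[
\PP(\tau\le b)\le2\,\PP(\cb)+C\,\EE[\co]\le C|\mu| ,
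\]
which is \eqref{eq:goal}.
\end{proof}

This proves \eqref{eq:main}. The statement on polar sets follows by exhausting $\R^n$ with compact sets and $(0,T)$ with compact intervals. The proof of Theorem \ref{thm:main} is complete.

\section{Applications}\label{sec:applications}

We first check Hypothesis \ref{hyp:X} on examples, and then draw some consequences of Theorem \ref{thm:main}.

\begin{remark}\label{rmk:check}
To verify \eqref{eq:lnd}, it is enough to find a scalar Cameron--Martin path $h$ which equals $0$ on $[0,s]$, equals $1$ on $[t,T]$, and has norm at most $C/\si(t-s)$. Indeed, $\xi(h)$ is then orthogonal to the increments outside $[s,t]$. With $\zeta$ as in Step 1 of the proof of Lemma \ref{lem:local}, we get $1=\EE[\xi(h)\zeta]\le\|h\|_\ch\|\zeta\|_{L^2}$.
\end{remark}

\begin{example}\label{ex:fbm}
Let $X=B^H$ with $H\in(1/4,1)$. Take $\si(u)=u^H$, $\alpha=\beta=H$ and $\rho=\max(1,\frac1{2H})$.

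If $H>1/2$, the increments are positively correlated, and $V_{1,1}(R;[s,t]^2)=(t-s)^{2H}$. If $H\le1/2$ and $[u,u']\subset[s,t]$, the function $\tau\mapsto\EE[X^1_\tau(X^1_{u'}-X^1_u)]$ is increasing on $[u,u']$ and nonincreasing on either side of it. Its increment over $[s,t]$ is nonnegative, so its total variation on $[s,t]$ is at most $2(u'-u)^{2H}$. Hence \eqref{eq:var} holds with $C=2$.

On the whole line, a smooth step $h$ has squared Cameron--Martin norm $c_H\int|\lambda|^{2H-1}|\widehat{h'}(\lambda)|^2d\lambda$, which is finite. After rescaling to the interval $[s,t]$ this becomes $C(t-s)^{-2H}$. Remark \ref{rmk:check} then gives \eqref{eq:lnd}.
\end{example}

\begin{example}
The left side of \eqref{eq:var} is subadditive in $R$ and nonincreasing in $\rho$. The left side of \eqref{eq:lnd} is superadditive in $R$, since it is an infimum of linear functions of $R$. Hence finite sums of independent fractional Brownian motions with Hurst parameters in $(1/4,1)$ are covered.

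For the same reason, we can treat the covariance $\int R_{H'}\,\mathfrak m(dH')$, where $R_{H'}$ is the covariance of $B^{H'}$ and $\mathfrak m$ is a nonzero finite measure on $[H,\frac12]$, with $\frac14<H<\frac12$. Here
\[
\si(u)^2=\int u^{2H'}\mathfrak m(dH'),\qquad\alpha=H,\qquad\beta=\tfrac12,\qquad\rho=\tfrac1{2H}.
\]
The choice $\mathfrak m(dH')=(H'-H)^{\delta-1}dH'$ with $\delta>0$ gives $\si(u)^2\asymp u^{2H}\log^{-\delta}(1/u)$ near $0$, which is not comparable to any power.
\end{example}

\begin{example}
Let $X_t=\Psi_t-\Psi_0$, where each component of $\Psi$ is a stationary random Fourier series on $[0,2\pi]$ whose $k$-th coefficients have variance $k^{-1-2H}$, with $H\in(1/4,1/2)$. For $T<2\pi$ small enough, \eqref{eq:var} holds with $\si(u)=u^H$ and $\rho=\frac1{2H}$ (see \cite{FGGR} and \cite[Section 5]{GeOT}). The Cameron--Martin norm is bounded by the periodic Sobolev norm of order $H+\frac12$. A smooth step rescaled to $[s,t]$, which returns to $0$ on $[T,2\pi]$, has Sobolev norm at most $C(t-s)^{-H}$. So Remark \ref{rmk:check} applies.
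\end{example}

In the elliptic case $\dd$ is locally comparable to the Euclidean distance, and $v(x,r)\asymp r^n$ for bounded $x$ and $r$. Computing $K$, we obtain the following form of Theorem \ref{thm:main}.

\begin{corollary}\label{cor:elliptic}
Let $X=B^H$ with $H\in(1/4,1)$. Let $V_0,\dots,V_d\in C_b^\infty$, and assume that $V_1,\dots,V_d$ span $\R^n$ at every point. For $0<a<b$ and all nonempty Borel subsets $A$ of a fixed compact set,
\[
\PP\big(Z([a,b])\cap A\neq\emptyset\big)\asymp
\begin{cases}
\Capa_{n-1/H}(A)&\text{if }nH>1,\\
\Capa_{\log}(A)&\text{if }nH=1,\\
1&\text{if }nH<1,
\end{cases}
\]
where $\Capa_{\log}$ corresponds to the kernel $1+\log_+(1/|x-y|)$. This applies in particular to $Z=B^H$.
\end{corollary}

Thus the polar sets of an elliptic equation do not depend on its coefficients. If $nH>1$, every Borel set of $\si$-finite $(n-1/H)$-dimensional Hausdorff measure has zero capacity, and is therefore polar. For instance, when $H=1/3$ and $n=4$, the solution almost surely avoids any given rectifiable curve at positive times. The bounds \eqref{eq:gap} do not decide this case.

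Since Theorem \ref{thm:main} holds for arbitrary sets, it can be iterated by the intersection-equivalence method of Peres \cite{Pe}. This gives a criterion for mutual intersections, a problem studied for rough equations in \cite{OSW}. The criterion includes the critical dimension.

\begin{corollary}
Let $Z^1,\dots,Z^k$ be independent solutions in $\R^n$ to equations as in Corollary \ref{cor:elliptic}, with Hurst parameters $H_i>1/n$. Set $\delta_i=n-1/H_i$ and $\delta=\delta_1+\dots+\delta_k$. Then for all Borel subsets $A$ of a fixed compact set,
\[
\PP\big(A\cap Z^1([a,b])\cap\dots\cap Z^k([a,b])\neq\emptyset\big)\asymp\Capa_\delta(A).
\]
In particular, the $k$ ranges have a common point with positive probability if and only if $\sum_i1/H_i>(k-1)n$.
\end{corollary}

\begin{proof}
Enclose the compact set in a half-open cube. Keep each of its half-open dyadic subcubes independently with probability $2^{-\delta}$, and let $\Pi_\delta$ be the set of points all of whose dyadic cubes are kept. By Lyons' theorem on percolation on trees \cite{Ly}, in its Euclidean form \cite{Pe}, we have $\PP(\Pi_\delta\cap A\neq\emptyset)\asymp\Capa_\delta(A)$ for Borel subsets $A$ of the cube.

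By Corollary \ref{cor:elliptic}, the random sets $Z^i([a,b])$ and $\Pi_{\delta_i}$ therefore hit every such set with comparable probabilities. Conditioning each time on the other sets, we may replace the ranges one after another by independent sets $\Pi_{\delta_1},\dots,\Pi_{\delta_k}$. Their intersection has the law of $\Pi_\delta$, which proves the first claim. The second one follows because a cube has positive capacity $\Capa_\delta$ if and only if $\delta<n$.
\end{proof}

\end{document}
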